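\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[scale=0.8]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\wa}{\mathsf{a}}
\newcommand{\wb}{\mathsf{b}}
\newcommand{\wc}{\mathsf{c}}
\newcommand{\wdd}{\mathsf{d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\dn}{dn}

\title{\Large\bf Edge correlation function of the 8-vertex model\\ throughout the disordered phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
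Casse computed the edge correlation function of the 8-vertex model when $a+c=b+d$. We treat the rest of the disordered phase. We give a spectral formula for this function and prove that it decays exponentially, with an explicit bound on the rate. When $(ab-cd)(a^2+b^2-c^2-d^2)>0$, we find its exact asymptotic order along the diagonals.

The proofs rest on the maximum principle, which forces every eigenvalue of the transfer matrix to be close to a finite product of elliptic functions. This also proves Baxter's formula for the free energy and the formula of Johnson, Krinsky and McCoy for the spectral gap. The Bethe ansatz is not used.
\end{abstract}

\section{Introduction}
\subsection*{The 8-vertex model}
Orient the edges of a square lattice on a torus. Put $\sigma_e=+1$ if the edge $e$ points right or up, and $\sigma_e=-1$ otherwise. A vertex with left and bottom spins $(i,j)$ and right and top spins $(i',j')$ has weight $\langle i'j'|R|ij\rangle$, where, in the basis $++,+-,-+,--$,
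\[
R=\begin{pmatrix}a&0&0&d\\0&b&c&0\\0&c&b&0\\d&0&0&a\end{pmatrix}.
\]
The probability of an orientation is proportional to the product of its vertex weights. We work in the \emph{disordered phase}: $a,b,c,d$ are positive and each is smaller than the sum of the other three. The spins are centred, so the \emph{edge correlation function} is
\[
C(e,e')=\lim_{N\to\infty}E_N[\sigma_e\sigma_{e'}],
\]
where $E_N$ is the expectation on the $N\times N$ torus and $N$ is even.

\subsection*{Known results}
Extending work of Kandel, Domany and Nienhuis~\cite{KDN} on the 6-vertex model, Casse~\cite{Casse} found a closed form for the edge correlation function with free boundary conditions when $a+c=b+d$. The case $a+d=b+c$ follows by a quarter turn. With $p=a/(a+c)$, $r=b/(b+d)$ and $p+r\ne1$, he deduced the bound
\begin{equation}\label{eq:casse}
O\big(\max(|1-2p|,|1-2r|)^{2n}/\sqrt n\big)
\end{equation}
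for edges differing by $(-n,n)$. His method needs the condition on the weights, which makes the model a Markov chain.

For general weights, Baxter~\cite{B72} computed the free energy, Johnson, Krinsky and McCoy~\cite{JKM} the leading eigenvalues and the correlation length, and Lashkevich and Pugai~\cite{LP} integral formulas for correlations. These derivations rely on unproved assumptions. Rigorous results cover special or perturbative cases, such as free fermions~\cite{FW}, weakly coupled Ising models~\cite{Mas} and the antiferroelectric 6-vertex model~\cite{DGHMT}. Even in the last case, D'Alimonte~\cite{DA} lists the identification of the subdominant eigenvector as open. We know of no earlier proof of exponential decay throughout the disordered phase.

\subsection*{Elliptic parameters}
Set
\[
\bar a=\tfrac12|a+c-b-d|,\quad \bar b=\tfrac12|a+d-b-c|,\quad \bar c=\tfrac12(a+b+c+d),\quad \bar d=\tfrac12|a+b-c-d|.
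\]
Then $\bar c>\bar a+\bar b+\bar d$. The weights treated in~\cite{Casse} are those with $\bar a\bar b=0$. \emph{From now on we take any other weights of the disordered phase}, that is, $\bar a\bar b\neq0$.

For $w>0$, let $k(w)$ be the elliptic modulus of nome $\ee^{-2w}$, let $\mathbf K(w)$ be its complete elliptic integral, and put
\[
s_w(u)=-i\sqrt{k(w)}\,\sn\big(2i\mathbf K(w)u/\pi,\,k(w)\big).
\]
If $\bar d>0$, there are $0<u_0<\lambda<\tau$ such that $(\bar a,\bar b,\bar c,\bar d)$ is proportional to the value at $u=u_0$ of
\begin{equation}\label{eq:par}
(\wa,\wb,\wc,\wdd)(u)=\big(s_\tau(\lambda-u),\ s_\tau(u),\ s_\tau(\lambda),\ s_\tau(\lambda)s_\tau(u)s_\tau(\lambda-u)\big).
\end{equation}
This is Baxter's parametrization of the principal regime~\cite[Sections 10.4 and 10.7]{B82}. If $\bar d=0$, we take $\tau=\infty$, $s_\infty=\sinh$ and $\wdd=0$. With $k=k(\lambda)$, $k'=\sqrt{1-k^2}$ and $\mathbf K=\mathbf K(\lambda)$, define
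\begin{equation}\label{eq:F}
\eta=\tfrac12\min(\lambda,\tau-\lambda),\qquad
F(x)=\frac{\dn(2\mathbf K(x+\eta)/\pi,\,k')}{\dn(2\mathbf K(x-\eta)/\pi,\,k')}.
\end{equation}
For $0<x<\lambda$ we have $0<F(x)=F(\lambda-x)<1$.

\subsection*{Edge correlation function without the condition $a+c=b+d$}
\begin{theorem}\label{thm:main}
The limit $C(e,e')$ exists and decays exponentially in the distance between $e$ and $e'$.

More precisely, suppose that $e$ and $e'$ are not on a common lattice line, and let $(m,n)$ join their midpoints. Put $\delta=u_0$ if $mn\le0$ and $\delta=\lambda-u_0$ otherwise. For every $x\in(0,\lambda-\delta)$ there is $K$, independent of the edges, such that
\[
|C(e,e')|\le K\,\frac{F(x)^{|m|}\,F(x+\delta)^{|n|}}{\sqrt{|m|+|n|}}.
\]
If $mn=0$, the numerator can be replaced by $F(\lambda/2)^{|m|+|n|}$.
\end{theorem}

The rate along the axes is the one predicted in~\cite{JKM}. Along the diagonals, the choice $x=(\lambda-\delta)/2$ gives $C(e,e+(\pm n,n))=O(\rho_\pm^{2n}/\sqrt n)$, where
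\[
\rho_+=F(u_0/2),\qquad \rho_-=F((\lambda-u_0)/2).
\]
The next theorem shows that this is the true order on both sides of Casse's hyperplane, and far from it.

\begin{theorem}\label{thm:sharp}
If $(ab-cd)(a^2+b^2-c^2-d^2)>0$, there are constants $A_\pm>0$ such that
\[
C\big(e,e+(\pm n,n)\big)\sim A_\pm\,\frac{\rho_\pm^{2n}}{\sqrt n}\qquad\text{as }n\to\infty.
\]
\end{theorem}

\begin{remark}
Let $\lambda\to\infty$ with $\eta$ and $u'=\lambda-u_0$ fixed. Then
\[
\bar a:\bar b:\bar c:\bar d\ \to\ 0:\sinh2\eta:\sinh(u'+2\eta):\sinh u',
\]
so the weights tend to the hyperplane $a+c=b+d$. Moreover
\[
\rho_-\to\frac{\cosh(u'/2-\eta)}{\cosh(u'/2+\eta)}=\frac{\bar b+\bar d}{\bar c}=|p-r|+|p+r-1|=\max(|1-2p|,|1-2r|),
\]
which is the rate in~\eqref{eq:casse}.
\end{remark}

Both theorems come from an exact formula, Proposition~\ref{prop:formula}, which takes the place of Casse's closed form. It expresses $C(e,e')$ as an integral of a product with one explicit factor for each lattice line between $e$ and $e'$.

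The method also gives the top of the spectrum. Put $\phi(u)=s_\tau(\lambda)^2-s_\tau(u)^2$, expand $\log\phi(u)=\sum_{j\in\ZZ}\phi_j\ee^{2ju}$ for $|\re u|<\lambda$, and define
\begin{equation}\label{eq:kappa}
\log\kappa(u)=\sum_{j\in\ZZ}\phi_j\,\frac{\cosh j(\lambda-2u)}{2\cosh j\lambda},\qquad -\lambda<\re u<2\lambda.
\end{equation}

\begin{theorem}\label{thm:gap}
Consider the row transfer matrix on $N$ sites with weights~\eqref{eq:par} at $u_0$, divided by $\kappa(u_0)^N$. As $N\to\infty$ through even integers, one eigenvalue tends to $1$ and one to $-1$, exponentially fast. The largest modulus of the other eigenvalues tends to $F(u_0)$.
\end{theorem}

By Lemmas~\ref{lem:sym} and~\ref{lem:limit}, the partition function per vertex for $(a,b,c,d)$ is then $\bar c\,\kappa(u_0)/s_\tau(\lambda)$, which is Baxter's formula.

Several of our tools are classical: the inversion relation~\cite{Str}, fusion~\cite{KRS}, and Baxter's $Z$-invariance~\cite{B78}. Kl\"umper and Zittartz~\cite{KZ} derived the product form of the eigenvalues from the inversion relation, assuming analyticity properties. For Heisenberg chains, the inversion relation is known in Hilbert--Schmidt norm~\cite{IMPZ}. Our new input is a bound in \emph{operator norm} (Lemma~\ref{lem:inv}), which applies to every eigenvalue. A spectral representation of correlations is also central to the work~\cite{DKLM} on the critical 6-vertex model.

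\subsection*{Content}
Section~\ref{sec:red} reduces the problem to the weights~\eqref{eq:par}. Section~\ref{sec:spec} describes all eigenvalues of the transfer matrix. Section~\ref{sec:formula} establishes the thermodynamic limit and the exact formula. The three theorems are proved in Section~\ref{sec:asym}, and Section~\ref{sec:concl} states what remains open.

Throughout, $K$ and $\epsilon$ are positive constants that may change from line to line. They do not depend on the size of the lattice.

\section{From the disordered phase to the principal regime}\label{sec:red}
Let $\sigma^1,\sigma^2,\sigma^3$ be the Pauli matrices and $\sigma^0=1$. For a finite set $X$ of edges, let $\langle\prod_{e\in X}\sigma_e^\gamma\rangle$ be the partition function with weights $(\bar a,\bar b,\bar c,\bar d)$ and $\sigma^\gamma$ inserted on each edge of $X$, divided by the same partition function without insertions. The following lemma records the symmetries of Fan and Wu~\cite{FW}.

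\begin{lemma}\label{lem:sym}
On a torus with even sides, the weights $(a,b,c,d)$ and $(\bar a,\bar b,\bar c,\bar d)$ have the same partition function. There is $\gamma\in\{1,2\}$ such that $E[\prod_{e\in X}\sigma_e]=\pm\langle\prod_{e\in X}\sigma_e^\gamma\rangle$ for all $X$. The sign does not depend on the torus, and it is $+$ for $X=\{e,e+(\pm n,n)\}$.
\end{lemma}

\begin{proof}
We have $R=\sum_\alpha w_\alpha\,\sigma^\alpha\otimes\sigma^\alpha$ with $2(w_0,w_1,w_2,w_3)=(a+b,c+d,c-d,a-b)$, and $\sigma_e$ is an insertion of $\sigma^3$. Four operations preserve the partition function.
\begin{itemize}
\item A common change of basis on all edges permutes $w_1,w_2,w_3$ together with the Pauli matrices.
\item Conjugation by $\sigma^\alpha$ on the horizontal edges changes two signs among $w_1,w_2,w_3$.
\item Replacing $R$ by $R(\sigma^\alpha\otimes\sigma^\alpha)$ puts $\sigma^\alpha$ on every edge, and these matrices cancel around each even vertex. It exchanges $w_0$ with $w_\alpha$, and exchanges the other two coefficients while changing their signs.
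\item Replacing $R$ by $-R$ has no effect.
\end{itemize}
They generate all permutations of the $w_\alpha$ combined with an even number of sign changes. An insertion $\sigma^\gamma$ follows the partition of the indices into $\{0,\gamma\}$ and its complement, up to a sign that is invariant under diagonal translations.

In the disordered phase, $a+b$ and $c+d$ both exceed $|a-b|$ and $|c-d|$. We can therefore reach $w_1\ge w_2>w_0\ge|w_3|$, which gives the barred weights. The two largest coefficients lie in different blocks of the partition, so $\gamma\ne3$.
\end{proof}

The function $s=s_w$ is odd, and is real and increasing on $(-w,w)$. It has simple zeros on $2w\ZZ+i\pi\ZZ$ and simple poles on the translate of this lattice by $w$. It satisfies
\begin{equation}\label{eq:s}
s(u+i\pi)=-s(u),\qquad s(w-u)=\frac1{s(u)},\qquad s(u+v)s(u-v)=\frac{s(u)^2-s(v)^2}{1-s(u)^2s(v)^2}.
\end{equation}
Thus $|s|=1$ on the lines $\re u=\pm w/2$, and $|s|<1$ between them. The function $|s(i\theta)|^2$ has a unique maximum modulo $\pi$, at $\theta=\pi/2$. This maximum is nondegenerate and equals $k(w)$, which decreases with $w$. For real $y$ we have $s_\lambda(y\pm i\pi/2)=\pm i\sqrt k/\dn(2\mathbf Ky/\pi,k')$.

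For $0<h\le\lambda/2$, put
\[
Q_{h,\theta}(u)=s_\lambda(u-h-i\theta)\,s_\lambda(u-\lambda+h-i\theta),\qquad F_h(x)=|Q_{h,\pi/2}(x)|.
\]
Then $F_\eta=F$.

\begin{lemma}\label{lem:pair}
For $0<x<\lambda$, $F_h(x)$ is smaller than $1$ and strictly decreasing in $h$. For $\theta\in[0,\pi]$,
\[
|Q_{h,\theta}(x)|\le F_h(x)\,\ee^{-\epsilon(\theta-\pi/2)^2},
\]
with $\epsilon$ locally uniform in $(x,h)$.
\end{lemma}

\begin{proof}
Write $s=s_\lambda$ and $p\oplus q=(p+q)/(1+pq)$. By~\eqref{eq:s}, $Q_{h,\theta}(x)=(X-Y)/(1-XY)$ with $X=s(x-\lambda/2-i\theta)^2$ and $Y=s(\lambda/2-h)^2$. The same identity gives $|X|=s(x-\lambda/2)^2\oplus|s(i\theta)|^2$. The hyperbolic triangle inequality in the disc gives
\[
|Q_{h,\theta}(x)|\le s(x-\lambda/2)^2\oplus|s(i\theta)|^2\oplus s(\lambda/2-h)^2.
\]
Equality holds at $\theta=\pi/2$, where $X<0$. Finally, $\oplus$ preserves $[0,1)$ and has positive partial derivatives there.
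\end{proof}

Let $R(u)$ be the matrix with weights~\eqref{eq:par}. It satisfies the Yang--Baxter equation~\cite[Section 10.4]{B82}
\[
R_{12}(u-v)R_{13}(u)R_{23}(v)=R_{23}(v)R_{13}(u)R_{12}(u-v).
\]
Let $P$ exchange the two tensor factors, and put $\check R=PR=RP$. Let $\chi_0=(|{+-}\rangle+|{-+}\rangle)/\sqrt2$ and $\chi_\alpha=(\sigma^\alpha\otimes1)\chi_0$. The eigenvalues of $\check R$ on $\chi_0,\chi_1,\chi_2,\chi_3$ are
\begin{equation}\label{eq:eig}
\wc+\wb,\qquad \wa+\wdd,\qquad \wa-\wdd,\qquad \wc-\wb.
\end{equation}
By~\eqref{eq:s}, $R(u)R(-u)=\phi(u)$. The function $\phi$ is even, positive on $i\mathbb R$, and has no zero or pole for $|\re u|<\lambda$. So~\eqref{eq:kappa} converges, with $\kappa(u)\kappa(-u)=\phi(u)$ and $\kappa(\lambda-u)=\kappa(u)$.

The matrix $r(u)=R(u)/\kappa(u)$ is holomorphic for $-2\eta<\re u<\lambda+2\eta$. Labelling its first factor by $0$, and writing $t_0$ for transposition in that factor, we have
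\begin{equation}\label{eq:r}
\begin{gathered}
r(0)=P,\qquad r(u)r(-u)=1,\qquad r(u)^*=r(\bar u),\\
r(\lambda-u)=\sigma_0^1\,r(u)^{t_0}\sigma_0^1,\qquad r(u+i\pi)=-\sigma_0^3\,r(u)\,\sigma_0^3.
\end{gathered}
\end{equation}

\section{Spectrum of the transfer matrix}\label{sec:spec}
Let $D=\{0<\re u<\lambda\}$. Fix purely imaginary numbers $\xi_1,\dots,\xi_N$. All estimates in this section are uniform in these numbers. For an interval of sites $I=[j,l]$, put
\[
\T_I(u)=r_{0l}(u-\xi_l)\cdots r_{0j}(u-\xi_j).
\]
We view it as a $2\times2$ matrix in the auxiliary space $0$ with operator entries. We omit $I$ when $I=[1,N]$, and set $t^\alpha(u)=\tr_0(\T(u)\sigma_0^\alpha)$ and $t=t^0$. By~\eqref{eq:r},
\begin{equation}\label{eq:T}
\T_I(u)^*=\T_I(-\bar u)^{-1},\qquad \T_I(\lambda-\bar u)_{i,j}=\big(\T_I(u)_{-i,-j}\big)^*.
\end{equation}
Hence $t^\alpha(u)^*=t^\alpha(\lambda-\bar u)$ for $\alpha=0,1,2$.

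Let $\M_I(u,v)=\T_I(u)\T'_I(v)$, where $\T'$ uses a second auxiliary space $0'$. The Yang--Baxter equation gives
\begin{equation}\label{eq:RTT}
\check R(u-v)\,\M_I(u,v)=\M_I(v,u)\,\check R(u-v).
\end{equation}
So the operators $t(u)$ commute. The family is closed under adjoints, and therefore has an orthonormal eigenbasis. Each eigenvalue $\Lambda(u)$ is holomorphic, is $i\pi$-periodic up to sign, and satisfies $\Lambda(\lambda-\bar u)=\overline{\Lambda(u)}$.

\subsection{Two norm estimates}
\begin{lemma}\label{lem:norm}
For $u\in\overline D$, every entry of $\T_I(u)$ has norm at most $1$.
\end{lemma}

\begin{proof}
By~\eqref{eq:T}, $\T_I(u)$ is unitary when $\re u=0$, and its entries on $\re u=\lambda$ are adjoints of entries on $\re u=0$. The entries are periodic up to sign, so the maximum principle applies.
\end{proof}

For $|\re u|\le\eta$, define operators $E_I^{\alpha\beta}(u)$ on the sites by
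\[
\T_I(u)\,\sigma_0^\beta\,\T_I(u)^{-1}=\sum_{\alpha=0}^3\sigma_0^\alpha\,E_I^{\alpha\beta}(u),
\]
and put $\hat\sigma_I^\beta=E_I^{0\beta}$. By~\eqref{eq:T}, $E_I^{\alpha\beta}(u)^*=E_I^{\alpha\beta}(-\bar u)$.

\begin{lemma}\label{lem:inv}
For $|\re u|\le\eta$,
\begin{equation}\label{eq:inv}
\|t(u)t(u+\lambda)-1\|\le3\prod_{j=1}^N|s_{2\eta}(u-\xi_j)|.
\end{equation}
For $\eta'<\eta$, $|\re u|\le\eta'$ and $\beta\ge1$, we have in operator norm
\begin{equation}\label{eq:local}
\T_I(u)\,\sigma_0^\beta\,\T_I(u)^{-1}=\hat\sigma_I^\beta(u)+O(\ee^{-\epsilon|I|}).
\end{equation}
Moreover, $\hat\sigma_I^\beta(u)$ is bounded uniformly in $I$, and changes by $O(\ee^{-\epsilon|I|})$ when $I$ is extended to the right.
\end{lemma}

\begin{proof}
By~\eqref{eq:T}, $(\T_I(u)^{-1})_{i,j}=\T_I(u+\lambda)_{-j,-i}$. Hence
\[
E_I^{\alpha\beta}(u)=\langle\chi_\alpha|\M_I(u,u+\lambda)|\chi_\beta\rangle .
\]
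Since $E_I^{\alpha0}=\delta_{\alpha0}$, this gives $t(u)t(u+\lambda)=1+\sum_{\alpha\ge1}E^{\alpha\alpha}(u)$.

Let $L_j^{\alpha\beta}$ denote $E_I^{\alpha\beta}$ for $I=\{j\}$. The $3\times3$ block $(E_I^{\alpha\beta})_{\alpha,\beta\ge1}$ is the product of the corresponding blocks of the $L_j$. The block of $L_j$ vanishes on $\xi_j+i\pi\ZZ$, because $P\sigma_0^\beta P=\sigma_j^\beta$. In the rest of the proof, $\alpha,\beta\ge1$.

\emph{Case $2\lambda<\tau$.} Here $\eta=\lambda/2$. By~\eqref{eq:eig}, the eigenvalues of $\check R(-\lambda)$ are
\[
g_0=0,\quad g_1=s_\tau(2\lambda)\big(1-s_\tau(\lambda)^2\big),\quad g_2=s_\tau(2\lambda)\big(1+s_\tau(\lambda)^2\big),\quad g_3=2s_\tau(\lambda).
\]
(If $\tau=\infty$, read $g_1=g_2=\sinh2\lambda$.) The last three are positive. On the line $\re u=-\lambda/2$, equation~\eqref{eq:T} gives $\M_I(u,u+\lambda)^*=\M_I(u+\lambda,u)^{-1}$. So by~\eqref{eq:RTT}, $\M_I^*\check R(-\lambda)\M_I=\check R(-\lambda)$ on this line. In particular,
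\[
\sum_{\alpha\ge1}g_\alpha\,(E_I^{\alpha\beta})^*E_I^{\alpha\beta}=g_\beta .
\]
Thus $\|E_I^{\alpha\beta}\|\le\sqrt{g_\beta/g_\alpha}$ on this line, and on $\re u=\lambda/2$ by taking adjoints. The quotient $E_I^{\alpha\beta}(u)/\prod_{j\in I}s_{2\eta}(u-\xi_j)$ is holomorphic between the two lines. The maximum principle gives
\begin{equation}\label{eq:E}
\|E_I^{\alpha\beta}(u)\|\le\sqrt{g_\beta/g_\alpha}\;\prod_{j\in I}|s_{2\eta}(u-\xi_j)|,\qquad|\re u|\le\eta .
\end{equation}

\emph{Case $2\lambda>\tau$.} By~\eqref{eq:s}, replacing $\lambda$ by $\tau-\lambda$ turns the weights~\eqref{eq:par} into a multiple of $(\wc,-\wdd,\wa,-\wb)(-u)$. These are the weights of $\sigma_0^2R_{0j}(-u)\sigma_j^2$. Scalar factors do not affect $E_I^{\alpha\beta}$. Since $R_{0j}$ commutes with $\sigma_0^2\sigma_j^2$, all the matrices $\sigma_0^2$ can be moved to one end of the product. The operators $E_I^{\alpha\beta}$ of the two models thus agree up to signs, a unitary conjugation and $(u,\xi)\mapsto(-u,-\xi)$. So~\eqref{eq:E} holds, with the constants $g_\alpha$ of the model $(\tau-\lambda,\tau)$.

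\emph{Case $2\lambda=\tau$.} Let $\tau\downarrow2\lambda$ in~\eqref{eq:E}. Then $g_1$ and $g_3$ have finite positive limits, and $g_2\to\infty$. So the estimate persists for $\beta\ne2$ and for $\alpha=\beta=2$, and $L_j^{21}=L_j^{23}=0$. The $3\times3$ blocks are now block triangular. Hence $E_I^{12}$ and $E_I^{32}$ are sums of $O(|I|)$ terms, each a product of one entry of some $L_j$ and two entries already estimated.

In all cases, the diagonal entries give~\eqref{eq:inv}, and $\|E_I^{\alpha\beta}\|\le K\ee^{-\epsilon|I|}$ for $|\re u|\le\eta'$. This proves~\eqref{eq:local}. Finally, adding a site $l$ to the right of $I$ adds $\sum_{\alpha\ge1}L_l^{0\alpha}E_I^{\alpha\beta}$ to $\hat\sigma_I^\beta$.
\end{proof}

\subsection{The eigenvalues}
When $\xi=0$, the operator $S=t(0)$ is the shift, with $S\sigma_j^\alpha S^{-1}=\sigma_{j+1}^\alpha$. The operator $\Sigma=\prod_j\sigma_j^3$ commutes with $t(u)$ and anticommutes with $t^1(u)$ and $t^2(u)$.

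\begin{proposition}\label{prop:spec}
Let $0<\eta'<\eta$. For large $N$, every eigenvalue satisfies, uniformly on $\overline D$,
\begin{equation}\label{eq:prod}
\Lambda(u)=\pm i^{\,n}\big(1+O(\ee^{-\epsilon N})\big)\prod_{j=1}^ns_\lambda(u-z_j).
\end{equation}
Here $\eta'<\re z_j<\lambda-\eta'$, and the multiset $\{z_j\}$ is invariant under $z\mapsto\lambda-\bar z$. For each $n\equiv N\pmod2$, exactly $2\binom Nn$ eigenvalues have $n$ zeros.

Suppose that $\xi=0$. If $N$ is even, the two eigenvectors with $n=0$ have $S=1$ and $S=-1$, and the same value of $\Sigma$. If $N$ is odd, some eigenvector with $n=1$ has $S=1$.
\end{proposition}

\begin{proof}
By~\eqref{eq:inv},
\begin{equation}\label{eq:invL}
\Lambda(u)\Lambda(u+\lambda)=1+O(\ee^{-\epsilon N})\qquad\text{for }|\re u|\le\eta'.
\end{equation}
So $\Lambda$ has no zero within distance $\eta'$ of $\partial D$. For imaginary $u$ the left side is $|\Lambda(u)|^2$, so $|\Lambda|=1+O(\ee^{-\epsilon N})$ on $\partial D$.

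Let $z_1,\dots,z_n$ be the zeros of $\Lambda$ in $D$ modulo $i\pi$. They have the stated symmetry. The product $\Pi(u)=\prod_js_\lambda(u-z_j)$ has the same zeros in $D$ and no pole in $\overline D$. It satisfies $\Pi(u)\Pi(u+\lambda)=(-1)^n$ and $\overline{\Pi(u)}=(-1)^n\Pi(\lambda-\bar u)$, so $|\Pi|=1$ on $\partial D$.

The maximum principle gives $\log|\Lambda/\Pi|=O(\ee^{-\epsilon N})$ in $\overline D$. By~\eqref{eq:invL}, this also holds within distance $\eta'$ of $\overline D$. Hence $\log(\Lambda/\Pi)$ has derivative $O(\ee^{-\epsilon N})$ on $\overline D$, and $\Lambda/\Pi$ is constant up to this error. The reflection symmetry identifies the constant as $\pm i^n$.

To count the eigenvalues, consider
\[
\mathcal N=-\frac1{\pi i}\int_0^{i\pi}t(u)^{-1}t'(u)\,du .
\]
By the argument principle and the reflection symmetry, its eigenvalues are the integers $n$. Move the parameters along the path $(\lambda+y,\tau+2y)$, $y\ge0$. Then $\eta$ increases, so by~\eqref{eq:inv} $t(u)$ stays invertible on the imaginary axis. Thus $\mathcal N$ is a continuous family of normal matrices with integer spectrum, and its multiplicities are constant. When $\xi=0$, the same holds jointly with $S$ and $\Sigma$.

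As $y\to\infty$, the weights of $r(u)$ tend to $(\ee^{-u},0,1,0)$ near the imaginary axis. Hence $\mathcal N$ tends to the diagonal operator that counts equal neighbouring spins on the ring. This operator has the stated properties. In particular, for even $N$ its kernel is spanned by the two alternating configurations.
\end{proof}

The zeros in~\eqref{eq:prod} either form a pair, giving a factor $Q_{h,\theta}$, or lie on $\re z=\lambda/2$, giving a square root of $Q_{\lambda/2,\theta}$. By Lemma~\ref{lem:pair},
\begin{equation}\label{eq:size}
|\Lambda(x+i\theta)|\le\big(1+O(\ee^{-\epsilon N})\big)\,F_{\eta'}(x)^{n/2},\qquad0<x<\lambda.
\end{equation}
Together with the count $2\binom Nn$, this gives, for fixed $x$ and $N/3\le M\le3N$,
\begin{equation}\label{eq:rest}
\sum_{\Lambda:\,n>0}|\Lambda(x)|^M=O(\ee^{-\epsilon N}).
\end{equation}

\section{An exact formula for the edge correlation function}\label{sec:formula}
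From now on $\xi=0$ and $N$ is even, unless stated otherwise. Let $\Omega_\pm$ be the unit eigenvectors with $n=0$. Their eigenvalues are $\Lambda_\pm=\pm1+O(\ee^{-\epsilon N})$. Fix $\gamma\in\{1,2\}$. For $u,v\in\overline D$ and $\mathbf x=(x_1,\dots,x_\ell)\in\overline D^\ell$, put
\[
G_N(u,\mathbf x,v)=\frac12\sum_\pm\frac{\langle\Omega_\pm,\ t^\gamma(u)\,t(x_1)\cdots t(x_\ell)\,t^\gamma(v)\,\Omega_\pm\rangle}{\Lambda_\pm(u)\Lambda_\pm(x_1)\cdots\Lambda_\pm(x_\ell)\Lambda_\pm(v)} .
\]
By Lemma~\ref{lem:norm}, these functions are bounded uniformly in $N$.

\subsection{The thermodynamic limit}
\begin{lemma}\label{lem:limit}
On the $N\times N$ torus, the partition function of $r(u_0)$ tends to $2$, and $\langle\prod_{e\in X}\sigma_e^\gamma\rangle$ converges for every finite $X$. The functions $G_N$ converge in $D^{\ell+2}$. Their limit is invariant under a common translation of all its arguments.
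\end{lemma}

\begin{proof}
Take a torus with $N$ columns and $M$ rows, where $M$ is even and $N/2\le M\le2N$. The $l$ rows containing $X$ form an operator $A$, whose norm is bounded by Lemma~\ref{lem:norm}. By~\eqref{eq:rest}, for $0<x<\lambda$,
\begin{equation}\label{eq:trace}
\tr\big(A\,t(x)^{M-l}\big)=\sum_\pm\Lambda_\pm(x)^{-l}\langle\Omega_\pm,A\Omega_\pm\rangle+O(\ee^{-\epsilon N}).
\end{equation}
The main term does not depend on $M$. Since $PRP=R$, rows and columns can be exchanged, so replacing $N$ by $N+2$ also changes the trace by $O(\ee^{-\epsilon N})$. This proves the first assertions.

Now let all arguments of $G_N$ have the same real part $x$, and let $A$ be the product of the $\ell+2$ operators in the definition of $G_N$. The trace in~\eqref{eq:trace} is $2G_N+O(\ee^{-\epsilon N})$. Read column by column, it equals $\tr(A'\,\tilde t(x)^N)$. Here $A'$ is a product of two Pauli matrices, and $\tilde t$ is a transfer matrix on $M$ sites with imaginary $\xi_j$, given by the imaginary parts of the arguments.

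By Proposition~\ref{prop:spec} and~\eqref{eq:rest}, this is within $O(\ee^{-\epsilon N})$ of the trace of $A'$ over the two eigenvectors of $\tilde t$ with $n=0$. That quantity depends on neither $N$ nor $x$. So $G_N$ converges on $x+i\mathbb R^{\ell+2}$, and the limit does not depend on $x$. By Vitali's theorem, $G_N$ converges in $D^{\ell+2}$. The sum of the partial derivatives of the limit vanishes on $x+i\mathbb R^{\ell+2}$, hence everywhere.
\end{proof}

Let $e,e'$ be edges not on a common line, with $e'$ not lower than $e$. Give each horizontal line the parameter $u_0$. Give each vertical line the parameter $\lambda$ if $e'$ is to the right of $e$, and $0$ otherwise. Let $v$ and $u$ be the parameters of the lines carrying $e$ and $e'$. Let $\mathbf x$ list the parameters of the lines passing strictly between the two midpoints.

We have $t(0)=S$, $t(\lambda)=S^{-1}$ and, as in~\cite{KMT}, $\sigma_1^\gamma=t^\gamma(0)S^{-1}=S\,t^\gamma(\lambda)$. So~\eqref{eq:trace} gives, in the infinite-volume limit,
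\begin{equation}\label{eq:CG}
\langle\sigma_e^\gamma\sigma_{e'}^\gamma\rangle=\lim_{N\to\infty}G_N(u,\mathbf x,v).
\end{equation}

\subsection{The spectral formula}
Let $D_+=\{-\eta<\re u<\lambda+\eta\}$. Let $\B$ be the set of functions $B(u)=\pm\prod_{j=1}^ns_\lambda(u-z_j)$ with $n\ge2$ even, $\eta\le\re z_j\le\lambda-\eta$, and $\{z_j\}$ invariant under $z\mapsto\lambda-\bar z$. These functions satisfy $|B|\le1$ on $\overline D$ and $\overline{B(u)}=B(\lambda-\bar u)$.

\begin{proposition}\label{prop:formula}
There are a finite measure $\nu$ on $\B$ and functions $f_B$, holomorphic on $D_+^2$ and $i\pi$-antiperiodic in each variable, with the following properties.
\begin{enumerate}
\item For each compact $\mathcal K\subset D_+^2$, $\int\sup_{\mathcal K}|f_B|\,d\nu<\infty$.
\item On $\overline D^{\ell+2}$, $G_N$ converges to
\begin{equation}\label{eq:formula}
G(u,\mathbf x,v)=\int_\B f_B(u,v)\prod_{j=1}^\ell B(x_j)\,d\nu(B).
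\end{equation}
This function is invariant under common translations within $D_+\times\overline D^\ell\times D_+$.
\item We have $\overline{f_B(u,v)}=f_B(\lambda-\bar v,\lambda-\bar u)$ and $f_B(\lambda-\bar v,v)\ge0$. For imaginary $v$, $f_B(u,v)=B(v)f_B(u,v+\lambda)$.
\end{enumerate}
\end{proposition}

With Lemma~\ref{lem:sym} and~\eqref{eq:CG}, this is the exact formula for $C(e,e')$.

\begin{proof}
Write $\approx$ for equality up to $o(1)$ in norm as $N\to\infty$. We use the three lines theorem in the following form: a bounded sequence of holomorphic functions on a strip that tends to $0$ uniformly on one vertical line does so on every interior vertical line.

Let $\Omega=\Omega_\pm$, $\Lambda=\Lambda_\pm$ and $V(v)=t^\gamma(v)\Omega/\Lambda(v)$. For imaginary $v$, $\T(v)$ is unitary. So~\eqref{eq:local} gives $t^\gamma(v)\approx\hat\sigma^\gamma(v)t(v)$ and, taking adjoints, $t^\gamma(v+\lambda)\approx t(v+\lambda)\hat\sigma^\gamma(v)$. With~\eqref{eq:inv}, we get
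\begin{equation}\label{eq:V}
V(v)\approx\hat\sigma^\gamma(v)\Omega,\qquad V(v)\approx\frac{t(v)}{\Lambda(v)}\,V(v+\lambda).
\end{equation}

The vector $\hat\sigma^\gamma(v)\Omega$ is holomorphic and bounded for $|\re v|\le\eta'$, for any $\eta'<\eta$. We use it to define $V$ to the left of $\overline D$. The matrix $\T(v)^{-1}$ is the matrix $\T(-v)$ with the sites in reverse order, so Lemma~\ref{lem:inv} also applies to $\T^{-1}\sigma_0^\gamma\T$. Since $t^\gamma(v+\lambda)=\tr_0(\T(v)^{-1}\sigma_0^\gamma)$, this extends $V$ to the right of $\overline D$ in the same way. By the three lines theorem, the definitions agree up to $o(1)$ on their overlaps, and~\eqref{eq:V} holds for $0\le\re v\le\eta'$. Thus $V$ is locally within $o(1)$ of a bounded sequence of holomorphic functions on $D_+$.

Let $V_{\ge n}$ be the projection of $V$ on the eigenvectors with at least $n$ zeros. By~\eqref{eq:V} and~\eqref{eq:size}, $\|V_{\ge n}(v)\|\le K\ee^{-\epsilon n}+o(1)$ on the line $\re v=\eta/2$. The three lines theorem then gives
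\begin{equation}\label{eq:tight}
\lim_{n\to\infty}\limsup_{N\to\infty}\|V_{\ge n}(v)\|=0\qquad\text{locally uniformly in }D_+.
\end{equation}
Also, $V$ is orthogonal to both $\Omega_+$ and $\Omega_-$, because it has the opposite value of $\Sigma$.

For an eigenvector $\psi$, let $B_\psi$ be the product in~\eqref{eq:prod} that approximates $\Lambda_\psi/\Lambda$. Define the complex measures
\[
\mu^N_{u,v}=\frac12\sum_\pm\sum_\psi\langle V(\lambda-\bar u),\psi\rangle\,\langle\psi,V(v)\rangle\,\delta_{B_\psi}.
\]
Then $G_N=\int\prod_jB(x_j)\,d\mu^N_{u,v}+o(1)$ on $\overline D^{\ell+2}$. These measures have bounded total variation. They are tight by~\eqref{eq:tight}, since for fixed $n$ the products $B_\psi$ lie in a compact set.

The polynomials in the variables $B(x)$, $x\in D$, are bounded, separate points and are closed under conjugation. By Lemma~\ref{lem:limit} and the Stone--Weierstrass theorem, $\mu^N_{u,v}$ converges weakly for $u,v\in D$. By Vitali's theorem, it converges for $u,v\in D_+$. The limit $\mu_{u,v}$ is carried by $\B$, because $\eta'$ is arbitrary in Proposition~\ref{prop:spec}.

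The family $\mu_{u,v}$ is holomorphic, antiperiodic and locally bounded in total variation. Expand it in a Fourier series in $(u,v)$, and let $\nu$ dominate all the coefficients. Cauchy's estimates show that the series of densities defines functions $f_B$ with property~1.

The map $B\mapsto B(x)$ is bounded and continuous also for $x\in\partial D$, so $G_N\to G$ on $\overline D^{\ell+2}$. Translation invariance extends from $D^{\ell+2}$ by analyticity and continuity. Property~3 follows, for $\nu$-almost every $B$, from the definition of $\mu^N_{u,v}$ and from~\eqref{eq:V}.
\end{proof}

On the functions with one pair of zeros, the integrand is explicit.

\begin{lemma}\label{lem:two}
For $B=\pm Q_{h,\theta}$ with $\eta\le h<\lambda/2$, put
\[
\varphi_B(v)=s_\lambda(v-h-i\theta)\mp s_\lambda(v-\lambda+h-i\theta).
\]
There are locally finite positive measures $\mu_\pm$ on $[\eta,\lambda/2)$ such that, on this part of $\B$,
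\[
f_B(u,v)\,d\nu(B)=\overline{\varphi_B(\lambda-\bar u)}\,\varphi_B(v)\,d\mu_\pm(h)\,d\theta .
\]
\end{lemma}

\begin{proof}
By~\eqref{eq:s}, $\varphi_B(v)=B(v)\varphi_B(v+\lambda)$. Therefore $f_B(u,\cdot)/\varphi_B$ extends to an elliptic function with periods $\lambda$ and $i\pi$. The function $B$ has winding number $-1$ along $[0,i\pi]$. By the argument principle, $\varphi_B$ has exactly one zero in a period cell. The elliptic function thus has at most one simple pole there, so it is constant.

By property~3, $f_B(u,v)$ is then a nonnegative multiple of $\overline{\varphi_B(\lambda-\bar u)}\varphi_B(v)$. The function $G$ determines the measures $f_B(u,v)\,d\nu$. Its invariance under imaginary translations makes the resulting positive measure invariant under translations of $\theta$.
\end{proof}

\section{Asymptotics: proofs of the theorems}\label{sec:asym}
\subsection{Upper bound: proof of Theorem~\ref{thm:main}}
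The limit exists by Lemmas~\ref{lem:sym} and~\ref{lem:limit}. Let $x_1,\dots,x_\ell$ lie in a compact subset of $(0,\lambda)$. Every $B\in\B$ has a factor $Q_{h,\theta}$ with $h\ge\eta$, or two zeros on $\re z=\lambda/2$. Its other factors are bounded by $1$. Lemma~\ref{lem:pair}, with the Cauchy--Schwarz inequality in the second case, gives
\[
\int_0^\pi\prod_{j=1}^\ell|B(x_j+i\theta)|\,d\theta\le\frac K{\sqrt{\ell+1}}\prod_{j=1}^\ell F(x_j),
\]
uniformly in $B$. Average~\eqref{eq:formula} over the translations by $i\theta$ and use property~1. We obtain
\[
|G(u,\mathbf x,v)|\le \frac K{\sqrt{\ell+1}}\prod_{j=1}^\ell F(x_j).
\]

In~\eqref{eq:CG} there are $|m|+O(1)$ vertical and $|n|+O(1)$ horizontal lines. If the vertical lines have parameter $0$, translate by $x$. The two parameters become $x$ and $x+\delta$. If they have parameter $\lambda$, translate by $-x$. The parameters become $\lambda-x$ and $\lambda-x-\delta$, and we use $F(\lambda-x)=F(x)$. If $mn=0$, all the parameters are equal, and we translate them to $\lambda/2$. This proves the stated bounds.

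It remains to treat two edges on a common line. By the symmetry between rows and columns, we may take them vertical, at distance $n$. In~\eqref{eq:trace} we then have $A=\sigma_1^\gamma\,t(u_0)^n\sigma_1^\gamma$. The vectors $\sigma_1^\gamma\Omega_\pm$ are orthogonal to $\Omega_+$ and $\Omega_-$, so~\eqref{eq:size} gives $|C(e,e')|\le F(u_0)^n$. \qed

\subsection{Exact order: proof of Theorem~\ref{thm:sharp}}
We have $4\bar c\bar d=|(a+b)^2-(c+d)^2|$ and $4\bar a\bar b=|(a-b)^2-(c-d)^2|$. So the hypothesis means that $s_\tau(\lambda)^2=\bar c\bar d/(\bar a\bar b)>1$. Equivalently, $\tau<2\lambda$, and then $2\eta=\tau-\lambda<\lambda$.

Fix $h_0\in(\eta,\lambda/2)$ and let $\U=\{\pm Q_{h,\theta}:\eta\le h\le h_0\}$. By Lemma~\ref{lem:pair},
\begin{equation}\label{eq:out}
|B(x)|\le\max\big(F_{h_0}(x),F(x)^2\big)<F(x)\qquad\text{for }B\in\B\setminus\U,\quad0<x<\lambda.
\end{equation}

\paragraph{Step 1: reduction to an atom.}
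By symmetry we may take $e$ horizontal. Let $e'=e+(\pm n,n)$. Put $x=u_0/2$ for the sign $+$, and $x=(\lambda+u_0)/2$ for the sign $-$. Then $F(x)=\rho_\pm$ and $x\ne\lambda/2$. After a translation, the horizontal lines have parameter $x$ and the vertical lines have parameter $\lambda-x$. Hence
\[
\langle\sigma_e^\gamma\sigma_{e'}^\gamma\rangle=\int_\B f_B(x,x)\,\overline{B(x)}\,|B(x)|^{2n-2}\,d\nu(B).
\]
By~\eqref{eq:out}, only $\U$ contributes at leading order. There we use Lemma~\ref{lem:two}. By Lemma~\ref{lem:pair}, the integral in $\theta$ is $O(F_h(x)^{2n}/\sqrt n)$, uniformly in $h$. For $h=\eta$, Laplace's method applies at $\theta=\pi/2$, where
\[
\overline{\varphi_B(\lambda-x)}\,\varphi_B(x)\,\overline{B(x)}=\alpha_1\alpha_2(\alpha_1\mp\alpha_2)^2 .
\]
Here $\alpha_1=|s_\lambda(x-\eta+i\pi/2)|$ and $\alpha_2=|s_\lambda(x-\lambda+\eta+i\pi/2)|$. These numbers are distinct, because $|s_\lambda(y+i\pi/2)|$ is even and strictly increasing on $[0,\lambda]$. By dominated convergence in $h$,
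\[
\sqrt n\,F(x)^{-2n}\,\langle\sigma_e^\gamma\sigma_{e'}^\gamma\rangle\ \longrightarrow\ K'\mu_+(\{\eta\})+K''\mu_-(\{\eta\}),\qquad K',K''>0.
\]

The barred weights are nonnegative, and the entries of $\sigma^1$ are the moduli of those of $\sigma^2$. So $|\langle\sigma_e^2\sigma_{e'}^2\rangle|\le\langle\sigma_e^1\sigma_{e'}^1\rangle$. It therefore suffices to show that, for $\gamma=2$, the measure $\mu_++\mu_-$ has an atom at $\eta$. We take $\gamma=2$ from now on. The atom will come from a pole of $G$ on the boundary of its domain.

\paragraph{Step 2: a second expression for $G$.}
This step is a form of the difference equation of~\cite{JMN}. Fix $m\ge0$, and let $I=[1,m]$ and $J=[m+1,N]$. For $u,v\in\overline D$, put $Y=\check R(u-v)^{-1}\sigma_0^2\,\check R(u-v)$ and
\[
H_{m,N}(u,v)=\frac12\sum_\pm\frac{\big\langle\Omega_\pm,\ \tr_{00'}\big[\M_J(u,v)\,\sigma_0^2\,\M_I(u,v)\,Y\big]\,\Omega_\pm\big\rangle}{\Lambda_\pm(u)\Lambda_\pm(v)} .
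\]
This is a linear combination of the entries of $Y$, which are meromorphic in $u-v$. By Lemma~\ref{lem:norm}, the coefficients are holomorphic and uniformly bounded. Pass to a subsequence along which they converge in $D^2$ for every $m$, and call the limit $H_m$.

Let $u$ be imaginary. By~\eqref{eq:local}, $\M_J\sigma_0^2\approx\hat\sigma_J^2(u)\M_J$. Also $\M_J\M_I=\M$, and~\eqref{eq:RTT} gives
\[
\tr_{00'}[\M(u,v)Y]=\tr_{00'}[\M(v,u)\sigma_0^2]=t^2(v)\,t(u).
\]
Finally, $\hat\sigma_J^2\approx S^m\hat\sigma^2S^{-m}$ by Lemma~\ref{lem:inv}. Hence, away from the poles of $Y$,
\[
H_{m,N}(u,v)\approx\frac12\sum_\pm\Big\langle\hat\sigma^2(-\bar u)\Omega_\pm,\ \Big(\frac{t(\lambda)}{\Lambda_\pm(\lambda)}\Big)^mV(v)\Big\rangle .
\]
The right side is holomorphic and bounded for $|\re u|\le\eta'$. It tends to $G(u+\lambda,\lambda^{(m)},v)$, where $x^{(m)}$ stands for $m$ copies of $x$. Clear the poles of $Y$ with a trigonometric polynomial and apply the three lines theorem. This gives $H_m(u,v)=G(u+\lambda,\lambda^{(m)},v)$ for $0<\re u<\eta$.

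Now translate by $-\lambda/2$ and continue analytically. For $u,v\in D$ with $\re u<\lambda/2+\eta$ and $\re v>\lambda/2-\eta$, we obtain
\begin{equation}\label{eq:HG}
H_m(u,v)=G\big(u+\lambda/2,\ (\lambda/2)^{(m)},\ v-\lambda/2\big).
\end{equation}

\paragraph{Step 3: the residue.}
Take $u=\lambda/2+y+i\pi/2$ and $v=\lambda-\bar u$, and let $y\uparrow\eta$. The eigenvalue of $\check R(2y)$ on $\chi_2$ is $s_\tau(\lambda-2y)(1-s_\tau(\lambda)s_\tau(2y))$. It has a simple zero at $y=\eta$. The other eigenvalues in~\eqref{eq:eig} are positive there, since $2\eta<\lambda$. Thus
\[
(\eta-y)\,Y\to K_0\,|\chi_2\rangle\langle\chi_0|,\qquad K_0>0.
\]

By~\eqref{eq:RTT}, the operator $r_{0j}(z+\eta)\,r_{0'j}(z-\eta)$ preserves the kernel $\mathbb C\chi_2$ of $\check R(2\eta)$. The induced operator on the site $j$ commutes with all Pauli matrices, so it is a scalar $\beta(z)$. Write $z_\pm=z\pm\eta$. Computing the two diagonal entries, and using $s_\tau(\lambda-z_-)=1/s_\tau(z_+)$, we find
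\[
\kappa(z_+)\kappa(z_-)\,\beta(z)=\wa(z_+)\wa(z_-)-\wc\,\wdd(z_+)=\wb(z_+)\wb(z_-)-\wc\,\wdd(z_-)=-\phi(z_+)\,\frac{s_\tau(z_-)}{s_\tau(z_+)} .
\]
The first two expressions give $\beta(\lambda-z)=\beta(z)$. The last shows that $|\beta|=1$ for imaginary $z$, where $z_-=-\overline{z_+}$. It also shows that, modulo $i\pi$, the zeros of $\beta$ in $D$ are $\eta$ and $\lambda-\eta$, both simple. By the maximum principle, $|\beta|=|Q_{\eta,0}|$. In particular, $\beta_0=\beta(\lambda/2+i\pi/2)$ has modulus $F(\lambda/2)$.

At $y=\eta$ we thus have $\sigma_0^2\M_I\chi_2=\beta_0^m\chi_0$. Since $u=\lambda-\bar v$, equation~\eqref{eq:T} gives
\[
\langle\chi_0|\M_J(u,v)|\chi_0\rangle=\frac12\sum_{i,j}\big(\T_J(v)_{i,j}\big)^*\,\T_J(v)_{i,j}.
\]
Now $\Lambda_\pm(v)\Omega_\pm=\sum_{i,j}\T_I(v)_{j,i}\T_J(v)_{i,j}\Omega_\pm$. So Lemma~\ref{lem:norm} gives $\sum_{i,j}\|\T_J(v)_{i,j}\Omega_\pm\|\ge|\Lambda_\pm(v)|$. By the Cauchy--Schwarz inequality,
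\begin{equation}\label{eq:res}
\lim_{y\uparrow\eta}(\eta-y)H_m(u,v)=K_0\,\beta_0^m\,\Gamma_m,\qquad\text{with }\tfrac18\le\Gamma_m\le2.
\end{equation}

\paragraph{Step 4: the atom.}
Let $z=-y+i\pi/2$, and consider the positive measures $d\pi_y=(\eta-y)f_B(\lambda-\bar z,z)\,d\nu$. By~\eqref{eq:HG},
\[
(\eta-y)H_m(u,v)=\int B(\lambda/2)^m\,d\pi_y .
\]
By~\eqref{eq:res} with $m=0$, their masses are bounded as $y\uparrow\eta$. For each $m$, the $m$-th moment has a limit of modulus at least $K_0F(\lambda/2)^m/8$. Taking $m$ large and using~\eqref{eq:out}, we get $\liminf_{y\uparrow\eta}\pi_y(\U)>0$.

On the other hand, the poles of $\varphi_B$ are simple, and the nearest to $z$ has real part $-h$. So $\int_0^\pi|\varphi_B(z)|^2d\theta\le K/(h-y)$. By Lemma~\ref{lem:two} and dominated convergence,
\[
\pi_y(\U)\le K\int_{[\eta,h_0]}\frac{\eta-y}{h-y}\,d(\mu_++\mu_-)(h)\ \longrightarrow\ K(\mu_++\mu_-)(\{\eta\}).
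\]
Hence the atom is positive. Lemma~\ref{lem:sym} completes the proof. \qed

\subsection{The gap: proof of Theorem~\ref{thm:gap}}
Proposition~\ref{prop:spec} and~\eqref{eq:size} give the two leading eigenvalues and the upper bound $F(u_0)$. It remains to find, for every large even $N$, an eigenvalue close to $\pm Q_{\eta,\pi/2}$.

If $\tau<2\lambda$, the atom found above shows that a weak limit of the measures $\mu^N_{u,v}$ charges every neighbourhood of $\{\pm Q_{\eta,\pi/2}\}$. This gives the eigenvalue.

Suppose that $\tau\ge2\lambda$, so that $\eta=\lambda/2$ and $F(\lambda/2)=k$. Let $Z(N',M)=\tr t(\lambda/2)^M$, where $t$ acts on $N'$ sites. This is symmetric in $N'$ and $M$, and all eigenvalues at $\lambda/2$ are real. Take an even $M=N/L+O(1)$, where $L$ is a large constant. Let $p$ and $-q$ be the two leading eigenvalues on $M$ sites, so that $p,q=1+O(\ee^{-\epsilon M})$. For $N/3\le N'\le N+1$ and $L$ large enough,
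\[
Z(N',M)=p^{N'}+(-q)^{N'}+O(k^{3M}).
\]

For even $N'$, the two leading eigenvalues on $N'$ sites give $Z(N',M)\ge2-O(k^{3M})$. Choose such an $N'$ in $[N/3,N/2]$. The power mean inequality gives
\[
p^{N/2}+q^{N/2}\ge2-O(k^{3M}).
\]

For $N'=N+1$, Proposition~\ref{prop:spec} provides an eigenvalue with a single zero $\lambda/2+i\theta$ and $\Lambda(0)=1$. By~\eqref{eq:prod}, $s_\lambda(\lambda/2+i\theta)^2\to-1$, which forces $\theta\to\pi/2$ modulo $\pi$. Thus $|\Lambda(\lambda/2)|\to\sqrt k$, and $Z(N+1,M)\ge(\sqrt k-o(1))^M$. Since $p^N$ and $q^N$ tend to $1$, it follows that
\[
p^{N/2}-q^{N/2}\ge(\sqrt k-o(1))^M.
\]

Squaring and adding these two inequalities, we get $Z(N,M)\ge2+(k-o(1))^M$. On $N$ sites, the eigenvalues with $n=0$ contribute $2+O(k^{3M})$. Those with $n\ge4$ contribute at most $(k+o(1))^{2M}$, by~\eqref{eq:size}. So one of the $2\binom N2$ eigenvalues with $n=2$ satisfies $|\Lambda(\lambda/2)|\ge k-o(1)$. By Lemma~\ref{lem:pair}, both its zeros tend to $\lambda/2+i\pi/2$. Hence $|\Lambda(u_0)|\to F(u_0)$. \qed

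\section{Conclusion}\label{sec:concl}
Together with~\cite{Casse}, which covers $\bar a\bar b=0$, our results describe the edge correlation function for all weights of the disordered phase. Three points remain open.

First, when $(ab-cd)(a^2+b^2-c^2-d^2)\le0$, we prove only the upper bound of Theorem~\ref{thm:main} for the correlation function. The spectral gap is still given exactly by Theorem~\ref{thm:gap}. What is missing is that the eigenvectors at the edge of the gap contribute to~\eqref{eq:formula} in the limit.

Second, we do not compute the measure $\nu$ or the constants $A_\pm$. So~\eqref{eq:formula} is less explicit than the closed form available when $a+c=b+d$.

Third, we use periodic boundary conditions, whereas~\cite{Casse} uses free ones. We have not shown that they give the same limit for general weights.

\begin{thebibliography}{99}
\bibitem{B72} R.~J. Baxter. Partition function of the eight-vertex lattice model. \emph{Ann. Phys.} 70 (1972), 193--228.
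\bibitem{B78} R.~J. Baxter. Solvable eight-vertex model on an arbitrary planar lattice. \emph{Phil. Trans. R. Soc. A} 289 (1978), 315--346.
\bibitem{B82} R.~J. Baxter. \emph{Exactly Solved Models in Statistical Mechanics}. Academic Press, 1982.
\bibitem{Casse} J.~Casse. Edge correlation function of the 8-vertex model when $a+c=b+d$. arXiv:1607.05030.
\bibitem{DA} L.~D'Alimonte. Baxter's formulas for planar critical FK-percolation with $q>4$ and the isotropic antiferroelectric 6-vertex model. arXiv:2612.13690.
\bibitem{DGHMT} H.~Duminil-Copin, M.~Gagnebin, M.~Harel, I.~Manolescu and V.~Tassion. Discontinuity of the phase transition for the planar random-cluster and Potts models with $q>4$. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 54 (2021).
\bibitem{DKLM} H.~Duminil-Copin, K.~K. Kozlowski, P.~Lammers and I.~Manolescu. Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-\frac12$. arXiv:2603.06268.
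\bibitem{FW} C.~Fan and F.~Y. Wu. General lattice model of phase transitions. \emph{Phys. Rev. B} 2 (1970), 723--733.
\bibitem{IMPZ} E.~Ilievski, M.~Medenjak, T.~Prosen and L.~Zadnik. Quasilocal charges in integrable lattice systems. arXiv:1603.00440.
\bibitem{JMN} M.~Jimbo, T.~Miwa and A.~Nakayashiki. Difference equations for the correlation functions of the eight-vertex model. \emph{J. Phys. A} 26 (1993).
\bibitem{JKM} J.~D. Johnson, S.~Krinsky and B.~M. McCoy. Vertical-arrow correlation length in the eight-vertex model and the low-lying excitations of the $X$-$Y$-$Z$ Hamiltonian. \emph{Phys. Rev. A} 8 (1973), 2526--2547.
\bibitem{KDN} D.~Kandel, E.~Domany and B.~Nienhuis. A six-vertex model as a diffusion problem: derivation of correlation functions. \emph{J. Phys. A} 23 (1990).
\bibitem{KMT} N.~Kitanine, J.~M. Maillet and V.~Terras. Form factors of the XXZ Heisenberg spin-$\frac12$ finite chain. \emph{Nucl. Phys. B} 554 (1999).
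\bibitem{KZ} A.~Kl\"umper and J.~Zittartz. Eigenvalues of the eight-vertex model transfer matrix and the spectrum of the XYZ Hamiltonian. \emph{Z. Phys. B} 71 (1988).
\bibitem{KRS} P.~P. Kulish, N.~Yu. Reshetikhin and E.~K. Sklyanin. Yang--Baxter equation and representation theory I. \emph{Lett. Math. Phys.} 5 (1981).
\bibitem{LP} M.~Lashkevich and Y.~Pugai. Free field construction for correlation functions of the eight-vertex model. arXiv:hep-th/9710099.
\bibitem{Mas} V.~Mastropietro. Ising models with four spin interaction at criticality. \emph{Comm. Math. Phys.} 244 (2004).
\bibitem{Str} Yu.~G. Stroganov. A new calculation method for partition functions in some lattice models. \emph{Phys. Lett. A} 74 (1979).
\end{thebibliography}

\end{document}
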